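\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lap}{\lessapprox}
\newcommand{\qed}{\hfill$\square$}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\title{Growth of the velocities for the 3D gravitational Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We prove that the largest speed in a compactly supported classical solution of the gravitational Vlasov--Poisson system in $\R^3$ grows at most like $t^{3/20+\eta}$, for every $\eta>0$. No smallness or symmetry is assumed. To our knowledge, no exponent below $2/3$ was available for attractive forces. The proof bounds the density at a point by the mass around it, using a maximal function integrated along backward trajectories. Interaction estimates then show that the fast particles carry very little mass. Whether the velocities remain bounded is left open.

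\section{Introduction}

This article concerns the long time behaviour of a collisionless self-gravitating gas in dimension 3. Its phase space density $f(t,x,v)\geq0$ solves
\begin{equation}\label{VP}
\begin{array}{l}
\displaystyle \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad t>0,\ (x,v)\in\R^3\times\R^3,\\[2mm]
\displaystyle E=K*\rho,\qquad K(x)=-\frac{x}{|x|^3},\qquad \rho(t,x)=\int_{\R^3}f(t,x,v)\,dv,
\end{array}
\end{equation}
with initial value $f_0\in C^1_c(\R^6)$.

Global classical solutions were constructed by Pfaffelmoser \cite{Pf}, Lions and Perthame \cite{LP}, and Schaeffer \cite{S1}. Their regularity is governed by the largest speed
$$
Q(t)=\sup\{|v|:\ (x,v)\in\mathrm{supp}\,f(s),\ 0\leq s\leq t\}.
$$
The energy controls the mean square speed for all time, but it does not prevent a small amount of matter from being accelerated indefinitely. Finding the growth rate of $Q(t)$ is a long-standing problem. Horst \cite{Horst} showed that the growth is at most linear, up to a logarithm. Sublinear bounds were obtained by Schaeffer \cite{S2} and Pallard \cite{Pa1}, with exponents $11/15$ and $2/3$, again up to logarithms. We know of no exponent below $2/3$ that applies to (\ref{VP}).

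More is known when $K$ is replaced by $-K$. The solution then disperses and its potential energy decays \cite{IR,Pe}. In that case the exponent was lowered in a series of papers, including \cite{Rein98,Pa2,CL,W1}, and Wang \cite{W2} recently obtained a bound uniform in time. No such decay holds for (\ref{VP}), which has compactly supported steady states. Our result is the following.

\begin{theo}\label{main}
Let $f_0\in C^1_c(\R^6)$ be nonnegative, and let $f$ be the global classical solution of (\ref{VP}). For every $\eta>0$ there is a constant $C$, depending only on $f_0$ and $\eta$, such that
$$
Q(t)\leq C(1+t)^{\frac{3}{20}+\eta}\qquad\hbox{for all }t\geq0.
$$
\end{theo}

In particular, the spatial support has radius $O(t^{23/20+\eta})$. The theorem does not decide whether $Q(t)$ is bounded, and we do not claim that the exponent is optimal.

The symmetries of the system explain the value $3/20$. Besides the Galilean transformations, (\ref{VP}) is invariant under
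$$
f(t,x,v)\longmapsto f(\beta t,\beta^{1/3}x,\beta^{-2/3}v),
$$
which preserves $\|f\|_{L^\infty}$ and multiplies the mass by $\beta$. Applied to a steady state, it produces a cluster with density of order $\beta^2$, internal speeds of order $\beta^{2/3}$, and field of order $\beta^{5/3}$. The energy allows this cluster to travel at speed $Q$ when $\beta=Q^{-2}$. Its own field is then of order $Q^{-10/3}$. Hence an estimate of $|E|$ along a trajectory, based on the conserved quantities, cannot be expected to control a time longer than $Q^{13/3}$. However, the internal forces of the cluster cancel in pairs. This cancellation gains the ratio $Q^{-7/3}$ between the internal speeds and $Q$, and leads to the time $Q^{20/3}$.

Two difficulties stand between this heuristic and a proof. First, the elementary bound on the density is $\rho\leq CQ^3$, whereas we need $Q^{-4}$ near a typical fast particle. We follow backward all the trajectories arriving at a given point, and stop each of them when a maximal function of $\nabla E$ has accumulated too much along it. Until they are stopped, these trajectories spread as free particles do. This gives a bound on the measure of the stopped ones, and therefore on the density. The dispersive Jacobian estimate goes back to Bardos and Degond \cite{BD}, for small data. Selecting trajectories through a maximal function integrated along the flow is a technique of Crippa and De Lellis \cite{CD}, also used by Vasseur \cite{Va} for the Navier--Stokes equations. Those two works rely on a given bound on the compression of the flow. Here the relevant Jacobian bound has to be produced by the stopping time itself.

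Second, a fast particle may meet the slow matter many times. We count these meetings with two-particle functionals. They are variants of the virial estimates of Perthame \cite{Pe} and of the interaction functionals in \cite{CKSTT,CH}, with cut-offs in the velocities.

Section 2 sets the notation. The density estimate is proved in Section 3. In Section 4 we show that the mass of the fast particles drops by a power of $Q$ from one velocity level to a higher one. Section 5 iterates this bound and turns it into a statement about every trajectory.

\section{Preliminaries and notation}

We use the following classical facts, which can be found in \cite{Rein07}. The solution is $C^1$, and its support is compact on bounded time intervals. It is constant along the trajectories $\ddot X=E(t,X)$, whose flow preserves the Lebesgue measure of $\R^6$. The mass $M=\iint f\,dx\,dv$ and $\|f(t)\|_{L^\infty}$ are conserved, and
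\begin{equation}\label{energy}
\sup_{t\geq0}\left(\iint|v|^2f\,dx\,dv+\|\rho(t)\|_{L^{5/3}}\right)<\infty.
\end{equation}
We assume $M>0$, and we fix $R_0$ such that $|x|\leq R_0$ on the support of $f_0$.

From now on we fix $0<\eps\leq1/3$ and $T>0$. We write $Q=Q(T)$, and we suppose that
\begin{equation}\label{H}
T\leq Q^{\frac{20}{3}-\eps}.
\end{equation}
Our goal is to bound $Q$ by a constant depending only on $f_0$ and $\eps$. We may therefore take $Q$ as large as needed in terms of these data. All times below belong to $[0,T]$.

A \emph{level} is a number $V=cQ$ with $0<c\leq1$. Only finitely many values of $c$ will occur, and they depend only on $\eps$. We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $f_0$, $\eps$ and these values of $c$. We write $A\lap B$ if, for every $\delta>0$, we have $A\leq C_\delta Q^\delta B$, where $C_\delta$ may depend in addition on $\delta$.

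We abbreviate $df=f(t,x,v)\,dx\,dv$ and $df'=f(t,x',v')\,dx'\,dv'$, and we set
\begin{align*}
m(t,x,r)&=\int_{|x'-x|\leq r}df', &
m_V(t,x,r)&=\int_{|x'-x|\leq r,\ |v'|\leq V}df',\\
\mu(V)&=\sup_{0\leq t\leq T}\int_{|v|\geq V}df, &
\theta_V(t,x)&=\sup_{r>0}\frac Qr\,m_V(t,x,r).
\end{align*}
Separating fast and slow particles gives
\begin{equation}\label{split}
m(t,x,r)\leq\mu(V)+\theta_V(t,x)\frac rQ\qquad\hbox{for all }r>0.
\end{equation}
The field is dominated by
\begin{equation}\label{field}
\EE(t,x)=\int\frac{\rho(t,y)}{|x-y|^2}\,dy=2\int_0^\infty m(t,x,r)\,\frac{dr}{r^3}.
\end{equation}
By (\ref{energy}) and the definition of $Q$, for every level $V$,
\begin{equation}\label{basic}
\rho\lesssim Q^3,\qquad \EE\lesssim Q^2,\qquad m(t,x,r)\lesssim\min(1,r^{6/5}),\qquad \mu(V)\lesssim Q^{-2}.
\end{equation}
Let $\DD$ be the set of integer powers of 2 in $[Q^{-10},Q^{10}]$. It has $O(\log Q)$ elements. Using $m\lesssim Q^3r^3$ for smaller radii and $m\leq M$ for larger ones, we get
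\begin{equation}\label{dyadic}
\theta_V(t,x)\lesssim Q^{-9}+\sum_{r\in\DD}\frac Qr\,m_V(t,x,r).
\end{equation}

The next lemma is a localized form of a standard estimate on the field.

\begin{lemm}\label{lipschitz}
Let $\rho\in C^1_c(\R^3)$ be nonnegative, let $E=K*\rho$, and let $B$ be the closed ball of center $x$ and radius $R$. There is a bounded function $g\geq0$ on $B$ such that
\begin{equation}\label{lip}
|E(y)-E(y')|\leq|y-y'|\,\big(g(y)+g(y')\big),\qquad y,y'\in B,
\end{equation}
and such that, for every $1<p<\infty$,
$$
\|g\|_{L^p(B)}\leq C_p\|\rho\|_{L^p(B(x,4R))}+CR^{3/p}\int_{|y-x|\geq2R}\frac{\rho(y)}{|y-x|^3}\,dy.
$$
\end{lemm}

\noindent{\bf Proof.}
Fix a smooth function $0\leq\zeta\leq1$, equal to 1 on $B(0,2)$ and supported in $B(0,4)$. Let $E_1=K*\big(\zeta((\cdot-x)/R)\,\rho\big)$. This field is $C^1$ with bounded gradient. If $\MM$ denotes the Hardy--Littlewood maximal operator, then (see \cite{Ha})
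$$
|E_1(y)-E_1(y')|\leq C|y-y'|\big(\MM|\nabla E_1|(y)+\MM|\nabla E_1|(y')\big).
$$
On $B$, the gradient of $E-E_1$ is bounded by a constant times the last integral in the statement. Thus (\ref{lip}) holds with
\begin{equation}\label{defg}
g=C\MM|\nabla E_1|+C\int_{|y-x|\geq2R}\frac{\rho(y)}{|y-x|^3}\,dy.
\end{equation}
The $L^p$ bound follows from the Calder\'on--Zygmund and maximal inequalities \cite{Stein}.\qed

\section{Dispersion along the trajectories}

We first compare the trajectories through one point with straight lines.

\begin{lemm}\label{stopping}
Fix $0<t\leq T$ and $x\in\R^3$. Let $g(s,y)\geq0$ be a bounded Borel function on the cone $\{0\leq s\leq t,\ |y-x|\leq Qs\}$. Assume that $g(s,\cdot)$ satisfies (\ref{lip}) for the field $E(t-s,\cdot)$ on the ball $|y-x|\leq Qs$. Let $\Lambda(s)\geq0$ satisfy $\int_0^ts\Lambda(s)\,ds\leq1/16$. Then
$$
\rho(t,x)\lesssim t^{-3}+\int_0^t\frac1{s^2}\int_{|y-x|\leq Qs}g(s,y)\,\one_{\{g(s,y)>\Lambda(s)\}}\,dy\,ds.
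$$
\end{lemm}

\noindent{\bf Proof.}
Let $\Sigma=\{v:f(t,x,v)>0\}$, so that $\rho(t,x)\lesssim|\Sigma|$. For $v\in\Sigma$, let $X_v(s)$ be the position at time $t-s$ of the trajectory passing through $(x,v)$ at time $t$. Then
$$
X_v(0)=x,\quad X_v'(0)=-v,\quad X_v''(s)=E(t-s,X_v(s)),\quad |X_v(s)-x|\leq Qs.
$$
The trajectories that are not yet stopped at time $s$ form the set
$$
\Sigma_s=\left\{v\in\Sigma:\ \int_0^s\tau\,g(\tau,X_v(\tau))\,d\tau\leq\frac18\right\}.
$$
Take $v,w\in\Sigma_s$. Put $D=X_v-X_w$ and $N=\sup_{0<\tau\leq s}|D(\tau)|/\tau$, which is finite. For $\sigma\leq s$, (\ref{lip}) gives
$$
|D(\sigma)+\sigma(v-w)|\leq\int_0^\sigma(\sigma-\tau)\,N\tau\,\big(g(\tau,X_v)+g(\tau,X_w)\big)\,d\tau\leq\frac{\sigma N}{4}.
$$
It follows first that $N\leq\frac43|v-w|$, and then that $|D(s)|\geq\frac23s|v-w|$. So $v\mapsto X_v(s)$ is injective on $\Sigma_s$, and its inverse has Lipschitz constant at most $3/(2s)$. Consequently, for every Borel function $h\geq0$,
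\begin{equation}\label{jacobian}
\int_{\Sigma_s}h(X_v(s))\,dv\leq\frac4{s^3}\int_{|y-x|\leq Qs}h(y)\,dy.
\end{equation}

Since $|X_v(t)|\leq R_0$ for $v\in\Sigma$, this yields $|\Sigma_t|\lesssim t^{-3}$. If $v\in\Sigma\setminus\Sigma_t$, the integral in the definition of $\Sigma_s$ is continuous in $s$ and reaches $1/8$ before time $t$. The values of $g$ below $\Lambda$ account for at most $1/16$. Hence
$$
\frac1{16}\leq\int_0^t\one_{\Sigma_s}(v)\,s\,\big(g\one_{\{g>\Lambda\}}\big)(s,X_v(s))\,ds.
$$
We integrate over $v\in\Sigma\setminus\Sigma_t$ and apply (\ref{jacobian}) for each $s$.\qed

\vskip0.3cm
We can now show that a surrounding mass $\beta$ creates a density of at most $\beta^2$, up to a small power of $Q$. This is the value suggested by the scaling.

\begin{prop}\label{density}
Let $t_0\in[0,T]$, $x_0\in\R^3$ and $\beta,\theta\geq0$ be such that
$$
m(t_0,x_0,r)\leq\beta+\theta\,\frac rQ\qquad\hbox{for all }r>0.
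$$
Then, for all $r,\ell>0$,
\begin{align}
m(t_0,x_0,r)&\lap(\beta^2+\theta)\,r^3,\label{dens1}\\
\EE(t_0,x_0)&\lap(\beta^2+\theta)\,\ell+\frac{\beta}{\ell^2}+\frac{\theta}{Q\ell}.\label{dens2}
\end{align}
The constants do not depend on $t_0,x_0,\beta,\theta,r,\ell$.
\end{prop}

\noindent{\bf Proof.}
Let $\lambda=\beta^2+\theta$, which is positive since $M>0$. For $0\leq t\leq t_0$ and $x\in\R^3$, define
$$
\omega(t,x)=\sqrt\lambda+\lambda\left(t_0-t+\frac{|x-x_0|}{Q}\right),\qquad
\Gamma=\max\left(1,\ \sup\frac{\rho}{\omega^2}\right).
$$
The number $\Gamma$ is finite. We will prove that $\Gamma\lap1$.

\vskip0.2cm\noindent{\bf Step 1: Bounds in a backward cone.}
Fix $(t,x)$ with $t\leq t_0$ and $\rho(t,x)>0$. Write $\omega=\omega(t,x)$, and note that $\lambda\leq\omega^2$. A particle located in $B(x,r)$ at time $t-s$ is, at time $t_0$, within distance $|x-x_0|+r+Q(t_0-t+s)$ of $x_0$. The hypothesis and the definition of $\Gamma$ therefore give, for $0\leq s\leq t$,
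\begin{align}
m(t-s,x,r)&\leq\omega+\omega^2\left(s+\frac rQ\right),\label{cone1}\\
\rho(t-s,y)&\leq\Gamma\left[\omega+\omega^2\left(s+\frac{|y-x|}{Q}\right)\right]^2.\label{cone2}
\end{align}
Since $|x|\leq R_0+Qt$, the ball $B(x,2R_0+Qt)$ contains the whole mass at time 0. Taking $s=t$ in (\ref{cone1}), we find $M\leq\omega+\omega^2(2t+2R_0)$, and so
$$
\omega^2\gtrsim(1+t)^{-1}.
$$
If $t\leq1$, then $\rho(t,x)\lesssim Q(1)^3\lesssim\omega^2$. If $\omega^2\geq Q^3$, then $\rho(t,x)\lesssim\omega^2$ by (\ref{basic}). In the next two steps we may thus assume that
\begin{equation}\label{range}
t\geq1,\qquad t^{-3}\lesssim\omega^2,\qquad Q^{-7}\lesssim\omega^2\leq Q^3.
\end{equation}

\vskip0.2cm\noindent{\bf Step 2: Bounds on the maximal function.}
For $0\leq s\leq t$, set
$$
R=Q\left(s+\frac1\omega\right),\qquad \overline m=\omega+\omega^2s=\frac{\omega^2R}{Q}.
$$
Let $g(s,\cdot)$ be given by Lemma \ref{lipschitz} for $\rho(t-s,\cdot)$ on the ball $B$ of center $x$ and radius $R$. Formula (\ref{defg}) and the regularity of $\rho$ show that $g$ is Borel and bounded in $(s,y)$. By (\ref{cone1}), we have $m(t-s,x,r)\leq2\overline m\,r/R$ for $r\geq R$. Hence
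$$
m(t-s,x,4R)\leq8\overline m,\qquad \int_{|y-x|\geq2R}\frac{\rho(t-s,y)}{|y-x|^3}\,dy\lesssim\frac{\overline m}{R^3}.
$$
H\"older's inequality, Lemma \ref{lipschitz} and $\rho\lesssim Q^3$ then give, for $p>1$,
$$
\int_Bg(s,y)\,dy\lesssim C_p\,\overline m\left[1+\left(\frac{Q^3R^3}{\overline m}\right)^{1-1/p}\right].
$$
By (\ref{H}) and (\ref{range}), $R\lesssim Q^8$ and $\overline m\gtrsim Q^{-4}$. Choosing $p$ close to 1, we obtain
\begin{equation}\label{gL1}
\int_Bg(s,y)\,dy\lap\omega+\omega^2s.
\end{equation}
When $s\leq1/\omega$, we have $Q/\omega\leq R\leq2Q/\omega$ and $\overline m\leq2\omega$. Moreover, (\ref{cone2}) gives $\rho(t-s,\cdot)\lesssim\Gamma\omega^2$ on $B(x,4R)$. Lemma \ref{lipschitz} with $p=3$ yields
\begin{equation}\label{gL3}
\int_Bg(s,y)^3\,dy\lesssim\Gamma^2\omega^5+\frac{\omega^9}{Q^6}\lesssim\Gamma^2\omega^5,\qquad s\leq\frac1\omega.
\end{equation}

\vskip0.2cm\noindent{\bf Step 3: Closing the estimate.}
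Let $S=\Gamma^{-1/2}\omega^{-1}$. We apply Lemma \ref{stopping} with $\Lambda(s)=1/(16Ss)$ for $s\leq S$ and $\Lambda(s)=0$ for $s>S$. For $s\leq S$ we use $g\one_{\{g>\Lambda\}}\leq g^3/\Lambda^2$ and (\ref{gL3}). For $s>S$ we use (\ref{gL1}). This gives
$$
\rho(t,x)\lap\omega^2+S^3\Gamma^2\omega^5+\frac{\omega}{S}+\omega^2\log\left(2+\frac tS\right)\lap\Gamma^{1/2}\omega^2.
$$
Taking the supremum over $(t,x)$, we find $\Gamma\lap\Gamma^{1/2}$. Hence $\Gamma\lap1$.

\vskip0.2cm\noindent{\bf Step 4: Conclusion.}
If $\lambda\geq Q^3$, then (\ref{dens1}) follows from (\ref{basic}). Suppose $\lambda\leq Q^3$. For $r\leq Q/\sqrt\lambda$ we have $\omega(t_0,\cdot)\leq2\sqrt\lambda$ on $B(x_0,r)$, so (\ref{dens1}) follows from $\Gamma\lap1$. For larger $r$, the hypothesis gives
$$
m(t_0,x_0,r)\leq\frac{2\lambda r}{Q}\leq\frac{2\lambda^2r^3}{Q^3}\leq2\lambda r^3.
$$
Finally, (\ref{dens2}) comes from (\ref{field}), using (\ref{dens1}) for $r\leq\ell$ and the hypothesis for $r\geq\ell$.\qed

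\section{Study of the fast particles}

The main result of this section is Proposition \ref{decay}. For a level $V$, we introduce
\begin{align*}
J(V)&=\int_0^T\!\!\int_{|v|\geq V}\EE(t,x)\,df\,dt,\\
G(V)&=\frac1{Q^2}\int_0^T\!\!\iint_{|v|\geq V}\frac{|v-v'|}{|x-x'|^2}\,df\,df'\,dt.
\end{align*}
The quantity $J$ bounds the total impulse received by the fast particles. The quantity $G$ bounds what remains after action and reaction have been paired. Like $\mu$, both are nonincreasing in $V$, and
\begin{equation}\label{crude}
G(V)\leq\frac2Q\,J(V),\qquad J(V)\lesssim TQ^2\mu(V).
\end{equation}

We begin with the meetings between fast and slow particles. For two levels $b<a$, let
$$
Y(a,b)=\sup_{r>0,\ |e|=1}\ \frac Qr\int_0^T\!\!\iint\one_{\{v\cdot e\geq a,\ |v'|\leq b,\ |(x-x')\cdot e|\leq r\}}\,df\,df'\,dt.
$$
The set $\{|v|\geq V\}$ is covered by the six half-spaces $\{\pm v_i\geq V/2\}$. Therefore
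\begin{equation}\label{sixdir}
\frac Qr\int_0^T\!\!\int_{|v|\geq V}m_{V/4}(t,x,r)\,df\,dt\leq6\,Y(V/2,V/4),\qquad r>0.
\end{equation}
We fix a smooth function $A:\R\to[0,1]$ with $0\leq A'\leq1$, such that $A'\geq1/4$ on $[-1,1]$ and $A'=0$ outside $[-2,2]$.

\begin{lemm}\label{fastslow}
For any two levels $b<a$,
\begin{align}
Y(a,b)&\lesssim\mu(b)+Q^{-1}J(b),\label{Y1}\\
Y(a,b)&\lesssim\mu(b)+G(b)+Q^{-3}J(b).\label{Y2}
\end{align}
\end{lemm}

\noindent{\bf Proof.}
Fix $r$ and $e$, and let $b<b'<a'<a$ be equally spaced. Choose cut-offs $\chi,\kappa$ with values in $[0,1]$, whose derivatives of order $j\leq2$ are $O(Q^{-j})$, and such that
$$
\chi(v)=\left\{\begin{array}{ll}1&\hbox{if }v\cdot e\geq a,\\0&\hbox{if }v\cdot e\leq a',\end{array}\right.\qquad
\kappa(v')=\left\{\begin{array}{ll}1&\hbox{if }|v'|\leq b,\\0&\hbox{if }|v'|\geq b'.\end{array}\right.
$$
Define
$$
\AAA(t,x)=\int\kappa(v')A\left(\frac{(x-x')\cdot e}{r}\right)df',\qquad I(t)=\int\chi(v)\AAA(t,x)\,df.
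$$
Then $0\leq\AAA\leq M$ and $0\leq I\leq M\mu(b)$. By (\ref{VP}),
$$
\dot I=\iint\chi(v)\kappa(v')\frac{(v-v')\cdot e}{r}A'\left(\frac{(x-x')\cdot e}{r}\right)df\,df'+F_1+F_2,
$$
where
\begin{align*}
F_1&=\int\AAA(t,x)\nabla\chi(v)\cdot E(t,x)\,df,\\
F_2&=\iint\chi(v)A\left(\frac{(x-x')\cdot e}{r}\right)\nabla\kappa(v')\cdot E(t,x')\,df\,df'.
\end{align*}
On the support of $\chi(v)\kappa(v')$ we have $(v-v')\cdot e\geq a'-b'\gtrsim Q$. So the first term in $\dot I$ is nonnegative, and its time integral controls the expression in the definition of $Y(a,b)$. Next,
$$
\int_0^T|F_1|\,dt\lesssim Q^{-1}J(b),\qquad \int_0^T|F_2|\,dt\lesssim\mu(b)\,Q^{-1}J(b)\lesssim Q^{-3}J(b).
$$
This proves (\ref{Y1}).

To prove (\ref{Y2}) we improve the bound on $F_1$. Since $K$ is odd,
$$
F_1=\frac12\iint\big[\AAA(t,x)\nabla\chi(v)-\AAA(t,x')\nabla\chi(v')\big]\cdot K(x-x')\,df\,df'.
$$
The bracket vanishes unless $v\cdot e\geq a'$ or $v'\cdot e\geq a'$. By symmetry,
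\begin{equation}\label{F1}
|F_1|\lesssim\iint_{v\cdot e\geq a'}\frac{Q^{-2}|v-v'|+Q^{-1}|\AAA(t,x)-\AAA(t,x')|}{|x-x'|^2}\,df\,df'.
\end{equation}
The time integral of the first part is at most $G(b)$. For the second part, let $\ell/2<|x-x'|\leq\ell$ with $\ell\in2^{\mathbb Z}$, and put $h=2r+\ell$. The properties of $A$ give
$$
|\AAA(t,x)-\AAA(t,x')|\leq\min\left(1,\frac\ell r\right)n(t,x,h)\leq\frac{3\ell}{h}\,n(t,x,h),
$$
where $n(t,x,h)$ is the mass, at time $t$, of the set $\{(y,w):|w|\leq b',\ |(x-y)\cdot e|\leq h\}$. By definition of $Y$,
$$
\int_0^T\!\!\int_{v\cdot e\geq a'}\frac{n(t,x,h)}{h}\,df\,dt\leq\frac{Y(a',b')}{Q}.
$$
Also, $m(t,x,\ell)/\ell\lesssim\min(\ell^{1/5},\ell^{-1})$ by (\ref{basic}), and this bound is summable over $\ell\in2^{\mathbb Z}$. The second part of (\ref{F1}) thus has time integral $\lesssim Q^{-2}Y(a',b')$. Applying (\ref{Y1}) to the levels $b'<a'$, we conclude that
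$$
\int_0^T|F_1|\,dt\lesssim G(b)+Q^{-2}\mu(b)+Q^{-3}J(b),
$$
which gives (\ref{Y2}).\qed

\vskip0.3cm
Two fast particles may have almost the same velocity. Their meetings are therefore counted with the weight $|v-v'|^2$.

\begin{lemm}\label{fastfast}
For every level $V$, the quantity
$$
W(V)=\sup_{r>0}\frac1r\int_0^T\!\!\iint\one_{\{|v|\geq V,\ |v'|\geq V,\ |x-x'|\leq r\}}\,|v-v'|^2\,df\,df'\,dt
$$
satisfies $W(V)\lesssim Q^{-1}\mu(V/2)+Q^{-2}J(V/2)$.
\end{lemm}

\noindent{\bf Proof.}
Let $\phi(x)=\sqrt{r^2+|x|^2}$. This function is convex, $|\nabla\phi|\leq1$, and $\nabla^2\phi\geq(3r)^{-1}\mathrm{Id}$ for $|x|\leq r$. Let $0\leq\chi\leq1$ vanish for $|v|\leq V/2$ and equal 1 for $|v|\geq V$, with $|\nabla\chi|\lesssim Q^{-1}$. Consider
$$
I(t)=\iint\chi(v)\chi(v')\,\nabla\phi(x-x')\cdot(v-v')\,df\,df'.
$$
We have $|I|\leq2Q\mu(V/2)^2$. The transport terms in $\dot I$ equal
$$
\iint\chi(v)\chi(v')\,(v-v')\cdot\nabla^2\phi(x-x')(v-v')\,df\,df'.
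$$
The gradient of the integrand of $I$ with respect to $(v,v')$ is $O(1)$ on the support of $df\,df'$. It vanishes unless both speeds are at least $V/2$. Hence the force terms in $\dot I$ have time integral $\lesssim\mu(V/2)J(V/2)$. We integrate in time and use $\mu(V/2)\lesssim Q^{-2}$.\qed

\begin{prop}\label{decay}
For every level $V$, and for $Q$ large enough,
$$
\mu(V)\lesssim Q^{-\eps/2}\,\mu(4^{-25}V).
$$
\end{prop}

\noindent{\bf Proof.}
We apply Proposition \ref{density} at each point $(t,x)$, with $\beta=\mu(V/4)\lesssim Q^{-2}$ and $\theta=\theta_{V/4}(t,x)$. Its hypothesis is (\ref{split}). Set
$$
Z(V)=\int_0^T\!\!\int_{|v|\geq V}\big(Q^{-4}+\theta_{V/4}(t,x)\big)\,df\,dt.
$$
Integrating (\ref{dens1}), and (\ref{dens2}) with $\ell=Q^{2/3}$, we get
\begin{equation}\label{JZ}
\int_0^T\!\!\int_{|v|\geq V}m(t,x,r)\,df\,dt\lap r^3Z(V),\qquad J(V)\lap Q^{2/3}Z(V).
\end{equation}

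\vskip0.2cm\noindent{\bf Step 1: Control of the impulse.}
By (\ref{dyadic}), (\ref{sixdir}), (\ref{Y1}) and (\ref{H}),
\begin{equation}\label{Zrec}
Z(V)\lap TQ^{-4}\mu(V)+Y(V/2,V/4)\lesssim Q^{8/3-\eps}\mu(V/4)+Q^{-1}J(V/4).
\end{equation}
Together with (\ref{JZ}), this gives, for every level,
$$
J(V)\lap Q^{10/3-\eps}\mu(V/4)+Q^{-1/3}J(V/4).
$$
We iterate this inequality 16 times. By (\ref{crude}) and (\ref{H}), the remainder satisfies
$$
Q^{-16/3}J(4^{-16}V)\lesssim Q^{10/3-\eps}\mu(4^{-16}V).
$$
Going back to (\ref{Zrec}) for the second bound below, we obtain
\begin{equation}\label{Jfinal}
J(V)\lap Q^{10/3-\eps}\mu(4^{-16}V),\qquad Z(V)\lap Q^{8/3-\eps}\mu(4^{-17}V).
\end{equation}

\vskip0.2cm\noindent{\bf Step 2: Control of the paired forces.}
In this step we write
$$
Z=Z(V),\quad Y=Y(V/2,V/4),\quad W=W(V/4),\quad \mu_*=\mu(4^{-18}V).
$$
We split $G(V)$ according to the size of $|x-x'|$. The pairs with $|x-x'|\leq Q^{-10}$ or $|x-x'|\geq Q^{10}/2$ contribute
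$$
\lesssim Q^{-1}\,T\mu(V)\,(Q^3Q^{-10}+Q^{-20})\lesssim Q^{-1}\mu_*.
$$
Every other pair satisfies $r/2<|x-x'|\leq r$ for some $r\in\DD$. Fix such an $r$. By (\ref{JZ}) and (\ref{sixdir}), the pairs with $|v'|\leq V/4$ contribute
$$
\lap\frac{1}{Qr^2}\min\left(r^3Z,\ \frac{rY}{Q}\right)\leq Q^{-3/2}(ZY)^{1/2}.
$$
By the Cauchy--Schwarz inequality and (\ref{JZ}), the pairs with $|v'|>V/4$ contribute
$$
\lap\frac1{Q^2r^2}\,(rW)^{1/2}(r^3Z)^{1/2}=Q^{-2}(ZW)^{1/2}.
$$
Summing over the $O(\log Q)$ radii,
\begin{equation}\label{Gsum}
G(V)\lap Q^{-1}\mu_*+Q^{-3/2}(ZY)^{1/2}+Q^{-2}(ZW)^{1/2}.
\end{equation}
Recall that $\eps\leq1/3$. From (\ref{Jfinal}), (\ref{Y2}) and Lemma \ref{fastfast},
$$
Z\lap Q^{8/3-\eps}\mu_*,\qquad Y\lap Q^{1/3-\eps}\mu_*+G(V/4),\qquad W\lap Q^{4/3-\eps}\mu_*.
$$
Substituting in (\ref{Gsum}) gives
$$
G(V)\lap Q^{-\eps}\mu_*+\left(Q^{-\eps}\mu_*\cdot Q^{-1/3}G(V/4)\right)^{1/2},
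$$
and so, for every level,
$$
G(V)\lap Q^{-\eps}\mu(4^{-18}V)+Q^{-1/3}G(V/4).
$$
We iterate this inequality 7 times. By (\ref{crude}) and (\ref{Jfinal}), the remainder satisfies $Q^{-7/3}G(4^{-7}V)\lap Q^{-\eps}\mu(4^{-23}V)$. Hence
\begin{equation}\label{Gfinal}
G(V)\lap Q^{-\eps}\mu(4^{-24}V).
\end{equation}

\vskip0.2cm\noindent{\bf Step 3: Control of the mass.}
Let $0\leq\chi\leq1$ vanish for $|v|\leq V/2$ and equal 1 for $|v|\geq V$, with $|\nabla^2\chi|\lesssim Q^{-2}$. For $Q$ large we have $V/2>Q(0)$, so $\int\chi\,df=0$ at time 0. Since $K$ is odd,
$$
\frac{d}{dt}\int\chi(v)\,df=\frac12\iint\big[\nabla\chi(v)-\nabla\chi(v')\big]\cdot K(x-x')\,df\,df'.
$$
The bracket is $O(Q^{-2}|v-v'|)$, and it vanishes when both speeds are below $V/2$. Thus $\mu(V)\lesssim G(V/2)$. The result follows from (\ref{Gfinal}), taking $\delta=\eps/2$ in the definition of $\lap$.\qed

\section{From the mass to the support}

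We now prove Theorem \ref{main}. Applying Proposition \ref{decay} successively $\lceil20/\eps\rceil$ times, we find
\begin{equation}\label{tiny}
\mu(Q/8)\lesssim Q^{-10}.
\end{equation}
Use (\ref{split}) at the level $Q/8$, and then (\ref{dens2}) with $\ell=1$. In view of (\ref{tiny}) and (\ref{dyadic}), at every point $(t,x)$,
\begin{equation}\label{Elast}
\EE(t,x)\lap Q^{-10}+\theta_{Q/8}(t,x)\lesssim Q^{-9}+\sum_{r\in\DD}\frac Qr\,m_{Q/8}(t,x,r).
\end{equation}

By compactness, some trajectory $X$ in the support of $f$ satisfies $|\dot X(t_1)|=Q$ at a time $t_1\leq T$. Let $e=\dot X(t_1)/Q$. For $Q$ large, $\dot X(0)\cdot e<Q/2$. Let $t_0$ be the last time before $t_1$ at which $\dot X\cdot e=Q/2$. Then $\dot X\cdot e\geq Q/2$ on $[t_0,t_1]$, and
\begin{equation}\label{gain}
\frac Q2\leq\int_{t_0}^{t_1}\EE(t,X(t))\,dt.
\end{equation}

It remains to count the slow matter that this trajectory meets. Let $0\leq\kappa\leq1$ equal 1 for $|v'|\leq Q/8$ and vanish for $|v'|\geq Q/4$, with $|\nabla\kappa|\lesssim Q^{-1}$. For $r>0$, set
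$$
I(t)=\int\kappa(v')\,A\left(\frac{(X(t)-x')\cdot e}{r}\right)df',
$$
so that $0\leq I\leq M$. For $t\in[t_0,t_1]$ we have $(\dot X(t)-v')\cdot e\geq Q/4$ on the support of $\kappa$. The force term in $\dot I$ is $\lesssim Q^{-1}Q^2\mu(Q/8)\lesssim Q^{-9}$, by (\ref{basic}) and (\ref{tiny}). Therefore
$$
\dot I(t)\geq\frac{Q}{16r}\,m_{Q/8}(t,X(t),r)-CQ^{-9}.
$$
Since $T\leq Q^7$, it follows that
$$
\frac Qr\int_{t_0}^{t_1}m_{Q/8}(t,X(t),r)\,dt\lesssim1\qquad\hbox{for all }r>0.
$$
Inserting this bound and (\ref{Elast}) in (\ref{gain}), we obtain $Q\lap1$. With $\delta=1/2$, this shows that $Q\leq Q_*$, where $Q_*$ depends only on $f_0$ and $\eps$.

For every $T>0$, then, either (\ref{H}) fails or $Q(T)\leq Q_*$. In both cases
$$
Q(T)\leq\max\left(Q_*,\ T^{1/(20/3-\eps)}\right).
$$
Choosing $\eps$ so small that $1/(20/3-\eps)\leq3/20+\eta$ completes the proof.\qed

\begin{thebibliography}{99}

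\bibitem{BD} C. Bardos and P. Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985).

\bibitem{CH} M. Chae and S.-Y. Ha. New Lyapunov functionals of the Vlasov--Poisson system. \emph{SIAM J. Math. Anal.} 37 (2006).

\bibitem{CL} Z. Chen and X. Li. Asymptotic growth of support and uniform decay of moments for the Vlasov--Poisson system. \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{CD} G. Crippa and C. De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008).

\bibitem{Ha} P. Haj\l asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996).

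\bibitem{Horst} E. Horst. On the asymptotic growth of the solutions of the Vlasov--Poisson system. \emph{Math. Methods Appl. Sci.} 16 (1993).

\bibitem{IR} R. Illner and G. Rein. Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case. \emph{Math. Methods Appl. Sci.} 19 (1996).

\bibitem{LP} P.-L. Lions and B. Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} 105 (1991).

\bibitem{Pa1} C. Pallard. A note on the growth of velocities in a collisionless plasma. \emph{Math. Methods Appl. Sci.} 34 (2011).

\bibitem{Pa2} C. Pallard. Growth estimates and uniform decay for a collisionless plasma. \emph{Kinet. Relat. Models} 4 (2011).

\bibitem{Pe} B. Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Pf} K. Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95 (1992).

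\bibitem{Rein98} G. Rein. Growth estimates for the solutions of the Vlasov--Poisson system in the plasma physics case. \emph{Math. Nachr.} 191 (1998).

\bibitem{Rein07} G. Rein. Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system. In \emph{Handbook of Differential Equations: Evolutionary Equations}, vol. 3. Elsevier, 2007.

\bibitem{S1} J. Schaeffer. Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions. \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{S2} J. Schaeffer. Asymptotic growth bounds for the Vlasov--Poisson system. \emph{Math. Methods Appl. Sci.} 34 (2011).

\bibitem{Stein} E. M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{Va} A. Vasseur. Higher derivatives estimate for the 3D Navier--Stokes equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).

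\bibitem{W1} Z. Wang. A Coulomb-corrected labeled energy and growth estimates for the Vlasov--Poisson system. arXiv:2607.26847, 2026.

\bibitem{W2} Z. Wang. Uniform velocity support for the repulsive Vlasov--Poisson system. arXiv:2611.30914, 2026.

\end{thebibliography}

\end{document}
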